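\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremold}{Theorem}
\renewcommand{\thetheoremold}{\Alph{theoremold}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\fin}{\hfill$\diamond$}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathfrak A}
\newcommand{\U}{\mathscr U}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Sup}{\overline S_{\rm rel}}
\newcommand{\Slow}{\underline S_{\rm rel}}
\newcommand{\two}{\mathbf 2}

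\title{The specific relative entropy and the Gibbs variational principle
for quantum lattice systems at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In classical statistical mechanics the specific relative entropy of a
translation invariant state with respect to a Gibbs state equals its excess
free energy. For quantum lattice systems this identity is known in one
dimension and at high temperature, and its general validity has been an open
problem. We show that it is false in every dimension $d\ge2$. For an explicit
finite range interaction and a product state, the relative entropy per site
stays below $31$ at every inverse temperature $\beta$, whereas the excess free
energy is at least $\beta$. In particular, equilibrium states need not be weak
Gibbs states.

We also determine what remains true. For every interaction of a standard class
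the specific relative entropy is at least $\min\{1,\beta_0/\beta\}$ times the
excess free energy, where $\beta_0$ depends only on the norm of the
interaction. The order $1/\beta$ is optimal. It follows that the relative
entropy form of the Gibbs variational principle holds in all dimensions and at
all temperatures, and that minimizing the relative entropy identifies the
interaction. Using the convexity of the pressure in the interaction we further
prove that in every KMS state macroscopic observables concentrate on their
equilibrium values, with errors exponentially small in the volume.
\end{abstract}

\noindent{\small\textbf{AMS subject classifications.} 82B10, 82B20, 46L60, 60F10}

\section{Introduction}
\label{Sec:Intro}
Relative entropy measures how well a model in thermal equilibrium describes a
given state of matter. It governs the probability of large fluctuations and
the error of statistical tests, and it is a natural misfit functional when
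interactions are to be inferred from data. Examples of the last use are the
coarse-graining method of Shell~\cite{Shel08} and the learning of quantum
Hamiltonians, cf.\ Anshu et al.~\cite{AAKS21}.

For classical particles Frommer and Hanke~\cite{FrHa22} have turned Shell's
proposal into a rigorous approach to the inverse problem of
Henderson~\cite{Hend74}. They fix the target state and regard the specific
relative entropy as a function of the potential of the model. In the
thermodynamic limit this function is the pressure plus an affine term. It is
therefore convex, and by the Gibbs variational principle, cf.\
Georgii~\cite{Geor95,Geor11}, it vanishes only at the true potential.

In this paper we take the same point of view for quantum spin systems on
$\Z^d$. Let $\nu$ be a translation invariant state, let $\omega$ be an
equilibrium (KMS) state of an interaction $\Phi$ at inverse temperature
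$\beta$, and denote by $\nu_\Lambda$ and $\omega_\Lambda$ their restrictions to
a cube $\Lambda$. The counterpart of the classical identity reads
\begin{equation}
\label{eq:identity}
   \lim_{\Lambda\uparrow\Z^d}\frac{S(\nu_\Lambda|\omega_\Lambda)}{|\Lambda|}
   \;=\; p(\beta\Phi)+\beta\,e(\Phi,\nu)-s(\nu) \;=:\; F(\nu,\beta\Phi)\,,
\end{equation}
where $p$, $e$ and $s$ are the pressure, the specific energy and the specific
entropy. We call $F$ the \emph{excess free energy}.

The study of the left-hand side of \eqref{eq:identity} goes back at least to
Hiai and Petz~\cite{HiPe93}. The inequality ``$\le$'' follows from Araki's
perturbation theory. Equality holds if $\omega_\Lambda$ is bounded above and
below by the local Gibbs state, up to factors $e^{o(|\Lambda|)}$. Jak\v si\'c,
Pillet and Tauber~\cite{JPT24} call such states \emph{weak Gibbs}, and they
call $\omega$ \emph{regular} if \eqref{eq:identity} holds for all $\nu$. Both
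notions are central to their work on the approach to equilibrium. Both
properties hold for classical interactions, for finite range interactions in
one dimension, and at high temperature; see \cite{JPT24}, which builds on
Araki~\cite{Arak69} and on Lenci and Rey-Bellet~\cite{LeRB05}. The proofs use
the analyticity of the dynamics in imaginary time, which can break down for
$d\ge2$, as Bouch~\cite{Bouc15} has shown. To the best of our knowledge it has
remained open whether \eqref{eq:identity} holds at low temperature for
$d\ge2$, and even whether a state with zero specific relative entropy has to
be an equilibrium state.

The theory of fluctuations meets the same obstacle. Large deviation results
are available at high temperature \cite{NeRe04,LeRB05}, for spin chains
\cite{Ogat10}, and under a decoupling hypothesis \cite{OgRB11}. Concentration
bounds have been obtained at high temperature \cite{KuSa20} or from an assumed
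decay of correlations \cite{Ansh16}. One expects exponential concentration
throughout the one-phase region. A bound of this kind is, for instance, a basic
hypothesis in Tasaki's treatment of thermalization~\cite{Tasa16}.

Our purpose is to settle these questions. After fixing the setting in
Section~\ref{Sec:setting}, we prove in Section~\ref{Sec:gvp} that all limit
points of the left-hand side of \eqref{eq:identity} lie between
\[
   \min\{1,\beta_0/\beta\}\,F(\nu,\beta\Phi)
   \qquad\text{and}\qquad F(\nu,\beta\Phi)\,.
\]
Thus the relative entropy is always comparable to the convex functional of the
variational framework of \cite{FrHa22}, and the Gibbs variational principle
follows. In Section~\ref{Sec:concentration} we treat an observable as a
direction in the space of interactions and derive exponential concentration at
all temperatures from the convexity of the pressure. In
Section~\ref{Sec:model} we construct a finite range model which shows that
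\eqref{eq:identity} is false for $d\ge2$ and that the factor $1/\beta$ cannot be
avoided. Section~\ref{Sec:consequences} draws the consequences for the weak
Gibbs property, for convexity, and for the fluctuations of the energy.

Several ingredients are borrowed. Analyticity for short imaginary times is
used at arbitrary temperature by Arad, Kuwahara and Landau~\cite{AKL16} to
bound energy distributions. The pinching argument in Section~\ref{Sec:gvp} is
that of Hiai and Petz~\cite{HiPe91} and Hayashi~\cite{Haya02}. That planar
trees can be grown in sufficiently many orders to compensate a factorial is
the observation behind Bouch's example. The moves of our model are a
reversible version of the echo algorithm of distributed
computing~\cite{Chan82}, run on Scheidegger's random river
network~\cite{Sche67}.

\section{The relative entropy in the thermodynamic limit}
\label{Sec:setting}
We refer to Bratteli and Robinson~\cite[Section~6.2]{BrRo97} for the following
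background. Attach the space $\C^q$ to every site of $\Z^d$. Let $\A_X$ be the
matrix algebra of a finite set $X\subset\Z^d$, and let $\A$ be the norm closure
of the union of these algebras. An interaction $\Phi$ is a translation
covariant family of selfadjoint elements $\Phi(X)\in\A_X$. We fix $r>0$ and
denote by $\U$ the space of interactions with
\[
   \norm{\Phi}\,=\,\sum_{X\ni0}e^{r|X|}\norm{\Phi(X)}\,<\,\infty\,.
\]
It contains all finite range interactions and all summable pair interactions.
We put
\begin{equation}
\label{eq:beta0}
   \beta_0\,=\,r/\norm{\Phi}\,.
\end{equation}

Unless stated otherwise $\Lambda=\{1,\dots,\ell\}^d$, and limits refer to
$\ell\to\infty$. The local Hamiltonian and the local Gibbs state are
\[
   H_\Lambda=H_\Lambda(\Phi)=\sum_{X\subset\Lambda}\Phi(X)\,,\qquad
   \rho_\Lambda=\frac{e^{-\beta H_\Lambda}}{Z_\Lambda}\,,\qquad
   Z_\Lambda=\Tr e^{-\beta H_\Lambda}\,.
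\]
The surface energy $W_\Lambda$ is the sum of the $\Phi(X)$ over all $X$ which
meet both $\Lambda$ and its complement. Let $w_\Lambda$ be the sum of
$e^{r|X|}\norm{\Phi(X)}$ over the same sets. By dominated convergence,
\begin{equation}
\label{eq:surface}
   \norm{W_\Lambda}\,\le\,w_\Lambda\,=\,o(|\Lambda|)\,.
\end{equation}
Writing $\ad_H=[H,\,\cdot\,]$ we have the standard estimate
\begin{equation}
\label{eq:comm}
   \norm{\ad_{H_\Lambda(\Phi)}^{\,n}A}\,\le\,
   n!\,\Bigl(\frac{2\norm{\Phi}}{r}\Bigr)^{n}e^{r|X|}\norm{A}
   \qquad\text{for $A\in\A_X$}\,,
\end{equation}
uniformly in $\Lambda$; see the proof of \cite[Theorem~6.2.4]{BrRo97}. The
interaction generates a dynamics $\tau_t=\tau^\Phi_t$ on $\A$, and
\eqref{eq:comm} also holds for its generator. By a \emph{$(\beta,\Phi)$-KMS
state} we mean any KMS state of $\tau^\Phi$ at inverse temperature $\beta>0$.
It need not be translation invariant.

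For density matrices we write $S(D)=-\Tr D\log D$ and
$S(D|D')=\Tr D(\log D-\log D')$. The relative entropy does not increase under
quantum channels. Applied to the measurement of a selfadjoint matrix $B$ this
gives
\begin{equation}
\label{eq:DV}
   S(D|D')\,\ge\,\Tr DB-\log\Tr D'e^{B}\,.
\end{equation}

For a translation invariant state $\nu$ the limits
\[
   p(\Phi)=\lim\frac{\log\Tr e^{-H_\Lambda(\Phi)}}{|\Lambda|}\,,\qquad
   e(\Phi,\nu)=\lim\frac{\nu(H_\Lambda(\Phi))}{|\Lambda|}\,,\qquad
   s(\nu)=\lim\frac{S(\nu_\Lambda)}{|\Lambda|}
\]
exist, and hence
\begin{equation}
\label{eq:F}
   \lim\frac{S(\nu_\Lambda|\rho_\Lambda)}{|\Lambda|}
   \,=\,p(\beta\Phi)+\beta\,e(\Phi,\nu)-s(\nu)\,=\,F(\nu,\beta\Phi)\,.
\end{equation}
As in \cite{FrHa22}, this is a convex function of the interaction. We recall
its main properties, which are due to Lanford and Robinson and to Araki; see
\cite{Arak74}, \cite[Section~6.2]{BrRo97} and \cite{Isra79}.

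\begin{theoremold}[Equilibrium states]
\label{Thm:A}
Let $\Phi,\Psi\in\U$ and $\beta>0$. Then $F(\nu,\beta\Phi)\ge0$ for every
translation invariant state $\nu$, with equality if and only if $\nu$ is a
$(\beta,\Phi)$-KMS state. Such states exist. The function
$t\mapsto p(\beta\Phi-t\Psi)$ is convex, and its left and right derivatives at
$t=0$ are the minimum and the maximum of $e(\Psi,\nu)$ over these states.
\end{theoremold}

Formula \eqref{eq:F} involves $\rho_\Lambda$, which is not the state that an
observer of the infinite system sees in $\Lambda$. For a KMS state $\omega$ we
therefore define
\[
   \Slow(\nu|\omega)=\liminf\frac{S(\nu_\Lambda|\omega_\Lambda)}{|\Lambda|}\,,
   \qquad
   \Sup(\nu|\omega)=\limsup\frac{S(\nu_\Lambda|\omega_\Lambda)}{|\Lambda|}\,.
\]
To compare $\omega_\Lambda$ with $\rho_\Lambda$ we identify $\A$ with its image
in the GNS representation of $\omega$. Let $\Omega$ be the cyclic vector, let
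$J$ be the modular conjugation, and let $L$ be the selfadjoint operator with
$e^{itL}A\Omega=\tau_t(A)\Omega$. Recall that $J\A J$ commutes with $\A$.

\begin{theoremold}[Araki's perturbation theory]
\label{Thm:B}
Let $\omega$ be a $(\beta,\Phi)$-KMS state, let $\Lambda$ be any cube, and put
$W=W_\Lambda$.
\begin{itemize}
\item[\rm(a)] The vector $\Xi=e^{-\beta(L-W)/2}\Omega$ is well defined. It
satisfies $J\Xi=\Xi$, $\bigl|\log\norm{\Xi}^2\bigr|\le\beta\norm{W}$, and
\[
   e^{-\beta(L-W)/2}A\Omega\,=\,JA^*\Xi\qquad\text{for all $A\in\A$}\,.
\]
\item[\rm(b)] The state defined by $\Xi/\norm{\Xi}$ has the form
$\rho_\Lambda\otimes\varphi$, where $\varphi$ is a state of the complement of
$\Lambda$.
\item[\rm(c)] Every density matrix $D\in\A_\Lambda$ satisfies
$S(D|\omega_\Lambda)\le S(D|\rho_\Lambda)+2\beta\norm{W}$. In particular,
$\omega_\Lambda$ is invertible.
\end{itemize}
\end{theoremold}

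Part (a) is contained in \cite[Theorem~5.1]{DJP03}. Part (b) is the Gibbs
condition, cf.\ \cite{ArIo74} and \cite[Section~6.2.2]{BrRo97}. Part (c)
follows from monotonicity and Araki's formula for the relative entropy of a
perturbed state \cite{Arak77}, which give
\[
   S(D|\omega_\Lambda)\,\le\,S(D\otimes\varphi\,|\,\omega)
   \,=\,S(D|\rho_\Lambda)+\beta\,(D\otimes\varphi)(W)-\log\norm{\Xi}^2 .
\]

\section{The Gibbs variational principle at arbitrary temperature}
\label{Sec:gvp}
At high temperature one has $\omega_\Lambda\le e^{Cw_\Lambda}\rho_\Lambda$.
This is the case $\theta=1$ of the following H\"older type inequality, which
is available at every temperature if $\theta$ is small enough.

\begin{lemma}
\label{Lem:Holder}
Let $\omega$ be a $(\beta,\Phi)$-KMS state, and let $0<\theta\le1$ with
$\theta\beta<\beta_0$. Then every positive definite $Y\in\A_\Lambda$ satisfies
\begin{equation}
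\label{eq:Holder}
   \omega(Y^\theta)\,\le\,e^{Cw_\Lambda}\,(\Tr\rho_\Lambda Y)^\theta ,
   \qquad C=\frac{2\theta\beta}{1-\theta\beta/\beta_0}\,.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index of $W_\Lambda$ and $w_\Lambda$. By \eqref{eq:comm} the
function $t\mapsto\tau_t(W)$ extends analytically to the disk $|z|<\beta_0/2$,
with $\norm{\tau_z(W)}\le w/(1-2|z|/\beta_0)$. The unitaries
$\Gamma_t=e^{it(L-W)}e^{-itL}$ solve $\Gamma_t'=-i\Gamma_t\tau_t(W)$ with
$\Gamma_0=1$. Their Dyson series shows that they belong to $\A$ and extend
analytically to the same disk, with
\[
   \norm{\Gamma_z}\,\le\,\exp\Bigl(\frac{|z|\,w}{1-2|z|/\beta_0}\Bigr).
\]
Since $e^{it(L-W)}\Omega=\Gamma_t\Omega$, the vector $\Omega$ is analytic for
$L-W$, with radius of convergence at least $\beta_0/2$. For
$R=\Gamma_{-i\theta\beta/2}\in\A$ we obtain
\begin{equation}
\label{eq:R}
   R\Omega=e^{\theta\beta(L-W)/2}\Omega\,,\qquad
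   \norm{R}^2\le\exp\Bigl(\frac{\theta\beta w}{1-\theta\beta/\beta_0}\Bigr).
\end{equation}

By Theorem~\ref{Thm:B}(a) the vector $R\Omega$ lies in the domain of
$e^{-\beta(L-W)/2}$. Therefore
\[
   G(z)\,=\,Y^{z/2}\,e^{-z\beta(L-W)/2}\,R\Omega
\]
is bounded and continuous on the strip $0\le\operatorname{Re}z\le1$ and
analytic in its interior. By \eqref{eq:R} we have $G(\theta)=Y^{\theta/2}\Omega$.

On the imaginary axis $\norm{G(z)}\le\norm{R}$. For $z=1+it$ put
$t'=-\beta t/2$ and $R_t=\Gamma_{t'}\tau_{t'}(R)\in\A$. Then
$\norm{R_t}=\norm{R}$ and $e^{it'(L-W)}R\Omega=R_t\Omega$, so that
Theorem~\ref{Thm:B}(a) gives
\[
   G(1+it)\,=\,Y^{(1+it)/2}\,(JR_t^*J)\,\Xi\,.
\]
Since $JR_t^*J$ commutes with $Y$, it follows from Theorem~\ref{Thm:B}(a) and
(b) that
\[
   \norm{G(1+it)}^2\,\le\,\norm{R}^2\norm{Y^{1/2}\Xi}^2
   \,\le\,\norm{R}^2e^{\beta w}\Tr\rho_\Lambda Y\,.
\]
The three lines theorem now yields
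$\omega(Y^\theta)=\norm{G(\theta)}^2\le
\norm{R}^2e^{\theta\beta w}(\Tr\rho_\Lambda Y)^\theta$.
Together with \eqref{eq:R} this proves \eqref{eq:Holder}.
\end{proof}

\begin{theorem}
\label{Thm:twosided}
Let $d\ge1$, $\Phi\in\U$ and $\beta>0$, and let $\beta_0$ be given by
\eqref{eq:beta0}. Then every $(\beta,\Phi)$-KMS state $\omega$ and every
translation invariant state $\nu$ satisfy
\begin{equation}
\label{eq:twosided}
   \min\Bigl\{1,\frac{\beta_0}{\beta}\Bigr\}\,F(\nu,\beta\Phi)
   \;\le\;\Slow(\nu|\omega)\;\le\;\Sup(\nu|\omega)\;\le\;F(\nu,\beta\Phi)\,.
\end{equation}
\end{theorem}

\begin{proof}
The upper bound is the known one. It follows from Theorem~\ref{Thm:B}(c),
\eqref{eq:surface} and \eqref{eq:F}.

For the lower bound let $K=-\log\rho_\Lambda$, and let
$\widetilde K=\lceil K\rceil$ be obtained by rounding up its eigenvalues. Since
$0\le K\le(2\beta\norm{\Phi}+\log q)|\Lambda|$, the matrix $\widetilde K$ has
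$m=O(|\Lambda|)$ distinct eigenvalues. Denote its spectral projections by
$E_1,\dots,E_m$.

Let $D\in\A_\Lambda$ be an invertible density matrix and put
$\widetilde D=\sum_jE_jDE_j$. Then $\widetilde D$ commutes with
$\widetilde K$. It is the average of $m$ unitary conjugates of $D$, one of which
is $D$ itself, and hence $D\le m\widetilde D$. For
$Y=\widetilde De^{\widetilde K}$ we thus have
\[
   \Tr\rho_\Lambda Y\,=\,\Tr\widetilde De^{\widetilde K-K}\,\le\,e
\]
and, by the operator monotonicity of the logarithm,
\[
   \Tr D\log Y\,\ge\,\Tr D\log D-\log m+\Tr DK\,=\,S(D|\rho_\Lambda)-\log m\,.
\]
Take $\theta$ as in Lemma~\ref{Lem:Holder}. Applying \eqref{eq:DV} with
$B=\theta\log Y$, and then \eqref{eq:Holder}, we arrive at
\[
   S(D|\omega_\Lambda)\,\ge\,\theta\,S(D|\rho_\Lambda)-\theta(1+\log m)-Cw_\Lambda\,.
\]
By continuity this holds for all density matrices, in particular for
$D=\nu_\Lambda$. We divide by $|\Lambda|$, let $\ell\to\infty$, and finally let
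$\theta$ increase to $\min\{1,\beta_0/\beta\}$.
\end{proof}

We can now state the quantum versions of the two forms of the Gibbs
variational principle which are used in \cite{FrHa22}.

\begin{corollary}[Gibbs variational principle]
\label{Cor:gvp}
Let $\omega$ be a $(\beta,\Phi)$-KMS state and let $\nu$ be translation
invariant.
\begin{itemize}
\item[\rm(a)] If $\nu$ is a $(\beta,\Phi)$-KMS state, then
$\Sup(\nu|\omega)=0$. Otherwise $\Slow(\nu|\omega)>0$.
\item[\rm(b)] If the target $\nu$ is a $(\beta,\Phi_*)$-KMS state for some
$\Phi_*\in\U$, then the specific relative entropy vanishes if and only if
$\Phi$ and $\Phi_*$ generate the same dynamics.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) follows from \eqref{eq:twosided} and Theorem~\ref{Thm:A}. By (a), the
relative entropy in (b) vanishes if and only if $\nu$ is a KMS state for both
dynamics. In that case both coincide with the rescaled modular group of $\nu$
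in its GNS representation \cite[Theorem~5.3.10]{BrRo97}. This representation is
faithful because $\A$ is simple, so the two dynamics are equal. The converse is
obvious.
\end{proof}

\section{Exponential concentration of macroscopic observables}
\label{Sec:concentration}
A macroscopic observable has the form $A_\Lambda=H_\Lambda(\Psi)$ with
$\Psi\in\U$. An example is the sum of those translates of a local observable
which are supported in $\Lambda$. In the classical case the generating function
of $A_\Lambda$ is the increment
\[
   \pi(t)\,=\,p(\beta\Phi-t\Psi)-p(\beta\Phi)
\]
of the pressure. In the quantum case the Golden--Thompson inequality relates
the two quantities, but in the direction that is useless for tail bounds. We
first prove a reverse inequality. Its error term starts with a double
commutator, as in the inequality of Falk and Bruch~\cite{FaBr69} for variances.

\begin{lemma}
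\label{Lem:reverseGT}
For selfadjoint matrices $K$ and $B$ we have
\[
   \log\Tr e^{-K}e^{B}\,\le\,\log\Tr e^{-K+B}
   +\bigl\|\cosh(\tfrac12\ad_B)K-K\bigr\|\,.
\]
\end{lemma}

\begin{proof}
After adding a constant to $K$ we may assume that $\rho=e^{-K}$ has trace one.
Put $M=\Tr\rho e^B$ and
\[
   D=e^{B/2}\rho\,e^{B/2}/M\,,\qquad D'=\rho^{1/2}e^{B}\rho^{1/2}/M\,.
\]
These density matrices have the same eigenvalues, so $S(D)=S(D')$.

Let $B=\sum_jb_jE_j$ be the spectral decomposition, and put $q_j=\Tr\rho E_j$
and $p_j=e^{b_j}q_j/M$. The channel which sends $j$ to
$\rho^{1/2}E_j\rho^{1/2}/q_j$ maps $(p_j)$ to $D'$ and $(q_j)$ to $\rho$. By
monotonicity (compare \cite{HiPe91}),
\[
   -S(D)+\Tr D'K\,=\,S(D'|\rho)\,\le\,\sum_jp_j\log\frac{p_j}{q_j}
   \,=\,\Tr DB-\log M\,.
\]
Since $K$ commutes with $\rho$, we have
$\Tr D'K=\Tr\rho Ke^B/M=\Tr D\,e^{-B/2}Ke^{B/2}$. This number is real, and
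therefore equal to $\Tr D\cosh(\frac12\ad_B)K$. It follows that
\[
   \log M\,\le\,S(D)-\Tr D(K-B)+\bigl\|\cosh(\tfrac12\ad_B)K-K\bigr\|\,.
\]
The first two terms on the right add up to at most $\log\Tr e^{-K+B}$, because
the relative entropy of $D$ with respect to $e^{-K+B}/\Tr e^{-K+B}$ is
nonnegative.
\end{proof}

\begin{theorem}
\label{Thm:concentration}
Let $d\ge1$, $\Phi,\Psi\in\U$ and $\beta>0$, and let $[\alpha_-,\alpha_+]$ be
the range of $e(\Psi,\nu)$ over all translation invariant $(\beta,\Phi)$-KMS
states $\nu$. For every $\varepsilon>0$ there exist $c>0$ and $\ell_0$ such that
every $(\beta,\Phi)$-KMS state $\omega$ satisfies
\[
   \omega\Bigl(\mathbf 1\Bigl\{\frac{A_\Lambda}{|\Lambda|}\notin
   [\alpha_--\varepsilon,\alpha_++\varepsilon]\Bigr\}\Bigr)\,\le\,e^{-c|\Lambda|}
   \qquad\text{for $\ell\ge\ell_0$}\,.
\]
Here $\mathbf 1\{\cdots\}$ is the corresponding spectral projection of
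$A_\Lambda=H_\Lambda(\Psi)$.
\end{theorem}

\begin{proof}
Let $t$ be so small that $u=|t|\norm{\Psi}/r\le1/2$. We apply \eqref{eq:comm},
with $\Psi$ in place of $\Phi$, to each term of $H_\Lambda(\Phi)$. This gives
\[
   \bigl\|\cosh(\tfrac t2\ad_{A_\Lambda})\beta H_\Lambda-\beta H_\Lambda\bigr\|
   \,\le\,\beta\norm{\Phi}\,|\Lambda|\sum_{k\ge1}u^{2k}\,\le\,\kappa t^2|\Lambda|
\]
with $\kappa=2\beta\norm{\Phi}\norm{\Psi}^2/r^2$. By Lemma~\ref{Lem:reverseGT},
\[
   \log\Tr\rho_\Lambda e^{tA_\Lambda}\,\le\,
   \bigl(\pi(t)+\kappa t^2\bigr)|\Lambda|+o(|\Lambda|)\,.
\]
Fix $\theta$ as in Lemma~\ref{Lem:Holder} and use that lemma with
$Y=e^{tA_\Lambda}$. For $t>0$ Markov's inequality then yields
\[
   \omega\bigl(\mathbf 1\{A_\Lambda\ge(\alpha_++\varepsilon)|\Lambda|\}\bigr)
   \,\le\,\exp\Bigl(-\theta\bigl(t(\alpha_++\varepsilon)-\pi(t)-\kappa t^2\bigr)
   |\Lambda|+o(|\Lambda|)\Bigr),
\]
uniformly in $\omega$. According to Theorem~\ref{Thm:A} we have
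$\pi(t)=\alpha_+t+o(t)$ as $t\downarrow0$. The coefficient of $|\Lambda|$ is
therefore negative for small $t>0$. The lower tail is treated by replacing
$\Psi$ with $-\Psi$.
\end{proof}

\begin{remark}
If there is only one translation invariant KMS state, then
$\alpha_-=\alpha_+$ for every $\Psi$. All macroscopic observables then obey the
law of large numbers with exponentially small errors. No assumption on the decay
of correlations is needed, so critical points are included.
\fin
\end{remark}

\section{A model with bounded relative entropy}
\label{Sec:model}
From now on $d\ge2$, and $e_1,e_2$ are the first two unit vectors. We take
$q=9$ and label the basis at a site $x$ by an \emph{arrow}
$a_x\in\{0,e_1,e_2\}$ and a \emph{spin} $\sigma_x\in\{0,1,2\}$. If $a_x\ne0$,
we call $x+a_x$ the \emph{parent} of $x$, and $x$ a \emph{child} of $x+a_x$. If
$a_x=0$, we call $x$ a \emph{root}. Every site has at most two children.

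The arrows never change. The spin at $x$ can make two kinds of moves, each in
both directions:
\begin{itemize}
\item[(M1)] between $0$ and $1$, provided that $x$ has a parent with spin $1$
and all children of $x$ have spin $0$;
\item[(M2)] between $1$ and $2$, provided that $x$ is a root or has a parent
with spin $1$, and all children of $x$ have spin $2$.
\end{itemize}
The conditions on the children are void if there are none. Let $T_x$ be the
symmetric matrix whose entry is one if two basis configurations differ by a move
at $x$, and zero otherwise. It belongs to the algebra of
$X_x=\{x,x\pm e_1,x\pm e_2\}$. Let $n_x$ be the projection onto
$\sigma_x\ne0$. We define a finite range interaction by
\begin{equation}
\label{eq:model}
   \Phi(\{x\})=n_x\,,\qquad\Phi(X_x)=-\tfrac14\,T_x\,,
\end{equation}
and $\Phi(X)=0$ for all other sets.

The part of $T_x$ which belongs to (M1) is bounded by the projection onto the
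event that $x$ has a parent with nonzero spin. The part which belongs to (M2) is
bounded by $n_x$. Summing over $x$ we get
\begin{equation}
\label{eq:positive}
   H_\Lambda\,\ge\,\Bigl(1-\frac34\Bigr)\sum_{x\in\Lambda}n_x\,\ge\,0\,.
\end{equation}
The $3^{|\Lambda|}$ configurations in which all spins vanish are annihilated by
$H_\Lambda$. Hence
\begin{equation}
\label{eq:pbounds}
   3^{|\Lambda|}\le Z_\Lambda\le9^{|\Lambda|}\,,\qquad
   \log3\le p(\beta\Phi)\le\log9\qquad\text{for all $\beta\ge0$}\,.
\end{equation}

As target we choose the product state $\nu$ in which every spin equals $2$ and
the arrows are independent and uniform on $\{e_1,e_2\}$. Thus
\begin{equation}
\label{eq:nu}
   \nu_\Lambda\,=\,2^{-|\Lambda|}\sum_{a\in\{e_1,e_2\}^\Lambda}
   |a,\two\rangle\langle a,\two|\,,
\end{equation}
where $\two$ is the configuration with all spins equal to $2$. Since $T_x$ has
zero diagonal, $e(\Phi,\nu)=1$. Moreover $s(\nu)=\log2$, so that
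\begin{equation}
\label{eq:Flarge}
   F(\nu,\beta\Phi)\,\ge\,\beta+\log(3/2)\,.
\end{equation}

\begin{theorem}
\label{Thm:counter}
Let $d\ge2$, and let $\Phi$ and $\nu$ be given by \eqref{eq:model} and
\eqref{eq:nu}. For every $\beta>0$ and every $(\beta,\Phi)$-KMS state $\omega$
we have
\[
   \Sup(\nu|\omega)\,\le\,31\,.
\]
In particular, the identity \eqref{eq:identity} is false for $\beta\ge31$.
\end{theorem}

The idea is as follows. A root with spin $1$ can send a signal down its tree by
(M1), and an echo can return by (M2). The root reaches the spin $2$ only when
the whole tree has done so. If the roots lie outside $\Lambda$, then the
exterior records whether this has happened. An eigenstate whose energy is of the
order of the surface thereby contributes a state of energy $|\Lambda|$ to
$\omega_\Lambda$. We have to show that its weight is only exponentially small.

Let
\[
   V=\{0,\dots,\ell+1\}^d,\qquad V'=\{-1,\dots,\ell+2\}^d,\qquad n=|V|\,.
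\]
We extend $a\in\{e_1,e_2\}^\Lambda$ by zero to $V'$. This makes $V$ a forest
whose set of roots is $V\setminus\Lambda$. Let $h_a(x)$ be the number of
descendants of $x\in V$, including $x$ itself. On the spins in $V$ consider the
matrix
\[
   H_a\,=\,\sum_{x\in V}\bigl(n_x-\tfrac14T_x\bigr)\,,
\]
with the arrows frozen to $a$. It is well defined, since all parents and
children of sites in $V$ belong to $V$. As in \eqref{eq:positive} we have
$H_a\ge0$.

We call $\sigma\in\{0,1,2\}^V$ \emph{admissible} if no root has spin $0$, and if
every site with spin $0$ or $2$ has the same spin as all its children. Moves
preserve admissibility. Indeed, a root cannot make the move (M1). When $x$
moves, its parent has spin $1$ and so imposes no constraint, and its children
have the spin that is required of them both before and after the move. Hence the
admissible configurations span an invariant subspace of $H_a$. Note that
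\begin{equation}
\label{eq:certify}
   \text{$\two$ is the only admissible configuration in which all roots have
   spin $2$.}
\end{equation}

\begin{lemma}
\label{Lem:amplitude}
The matrix $H_a$ has a normalized eigenvector $\psi_a$ which is supported on the
admissible configurations, whose eigenvalue satisfies
$0\le E_a\le|V\setminus\Lambda|$, and for which
\begin{equation}
\label{eq:amplitude}
   \psi_a(\two)\,\ge\,3^{-n/2}(4e)^{-2n}\prod_{x\in V}h_a(x)^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi=\psi_a$ be a ground state of $H_a$ in the admissible subspace. The
off-diagonal entries of $H_a$ are nonpositive, so we can choose $\psi\ge0$. The
configuration with spin $1$ at the roots and spin $0$ elsewhere is admissible,
and this gives the upper bound for $E_a$.

Write $\sigma'\sim\sigma$ if the two configurations differ by one move. The
diagonal entries of $H_a$ are at most $n$, and $E_a\ge0$. The eigenvalue
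equation therefore implies
\[
   \psi(\sigma)\,\ge\,\frac1{4n}\sum_{\sigma'\sim\sigma}\psi(\sigma')
\]
for every admissible $\sigma$. If there are $N$ sequences of $m$ moves leading
from $\sigma$ to $\two$, then iteration gives
\begin{equation}
\label{eq:paths}
   \psi(\two)\,\ge\,N\,(4n)^{-m}\,\psi(\sigma)\,.
\end{equation}

Since $\psi$ is normalized, there is an admissible $\sigma$ with
$\psi(\sigma)\ge3^{-n/2}$. We move from $\sigma$ to $\two$ in two stages.

First we raise the $m_0$ spins which equal $0$ to $1$, in any order in which
each of these sites precedes its children. All these moves are allowed by (M1).
In fact, such a site $x$ is not a root, and its children still have spin $0$.
Its parent has either been raised already, or had spin $1$ from the start by
admissibility. By Lemma~\ref{Lem:hook} in the appendix there are at least
$m_0!/\prod_xh_a(x)$ such orders.

Now all spins equal $1$ or $2$, and every parent of a site with spin $1$ has
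spin $1$. We raise the $m_1$ spins which equal $1$ to $2$, in any order in which
each of these sites comes after those of its children that have spin $1$. These
moves are allowed by (M2), and there are at least $m_1!/\prod_xh_a(x)$ such
orders.

For $0\le k\le n$ we have $k!\,(4n)^{-k}\ge n!\,(4n)^{-n}\ge(4e)^{-n}$. Using
this for $k=m_0$ and $k=m_1$ in \eqref{eq:paths}, with $m=m_0+m_1$, we obtain
\eqref{eq:amplitude}.
\end{proof}

\begin{proposition}
\label{Prop:lower}
Every $(\beta,\Phi)$-KMS state $\omega$ satisfies the operator inequality
\begin{equation}
\label{eq:lower}
   \omega_\Lambda\,\ge\,\gamma_\Lambda\sum_{a\in\{e_1,e_2\}^\Lambda}
   \psi_a(\two)^2\;|a,\two\rangle\langle a,\two|\,,
\end{equation}
where
$\gamma_\Lambda=9^{-|V'|}\exp\bigl(-\beta|V\setminus\Lambda|-2\beta\norm{W_{V'}}\bigr)$.
\end{proposition}

\begin{proof}
Let $\mathfrak B\subset\A$ be the matrix algebra of the arrows in $V'$ and the
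spins in $V$. Let $\Pi_a\in\mathfrak B$ be the rank one projection onto
$|a\rangle\otimes\psi_a$.

We claim that $\Pi_a$ is invariant under the dynamics. The interaction does not
change the arrows. If the arrows in $V'$ equal $a$, then the terms
$n_x-\frac14T_x$ with $x\in V$ add up to $H_a$. Moreover, a site outside $V$
then has no child in $V$, because only the arrows in $\Lambda$ are nonzero, and
no parent in $V$, because the arrows in $V'\setminus V$ vanish. So the terms with
$x\notin V$ do not involve the spins in $V$. Hence $\Pi_a$ commutes with the
Hamiltonian of every cube containing $V'$, and $\tau_t(\Pi_a)=\Pi_a$.

The KMS condition now gives $\omega(\Pi_aA)=\omega(A\Pi_a)$ for all $A\in\A$.
Thus the mutually orthogonal projections $\Pi_a$ commute with the density matrix
$\omega_{\mathfrak B}$ of $\omega$ on $\mathfrak B$, and therefore
\begin{equation}
\label{eq:omegaB}
   \omega_{\mathfrak B}\,\ge\,\sum_a\omega(\Pi_a)\,\Pi_a\,.
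\end{equation}

To bound $\omega(\Pi_a)$ from below, extend $|a\rangle\otimes\psi_a$ to a unit
vector $\phi$ of the cube $V'$ by giving the sites in $V'\setminus V$ the spin
$0$. Then $\langle\phi,H_{V'}\phi\rangle=E_a$. Jensen's inequality and
Theorem~\ref{Thm:B}(c), applied to the cube $V'$ and to
$D=|\phi\rangle\langle\phi|$, give
\[
   \omega(\Pi_a)\,\ge\,\langle\phi,\omega_{V'}\phi\rangle
   \,\ge\,e^{-S(D|\omega_{V'})}
   \,\ge\,Z_{V'}^{-1}\,e^{-\beta E_a-2\beta\norm{W_{V'}}}\,\ge\,\gamma_\Lambda\,.
\]
The last step uses \eqref{eq:pbounds} and Lemma~\ref{Lem:amplitude}.

Finally, $\omega_\Lambda$ is the partial trace of $\omega_{\mathfrak B}$ over
the arrows in $V'\setminus\Lambda$ and the spins in $V\setminus\Lambda$. This
partial trace is a sum of positive semidefinite matrices, one for each basis
configuration of these variables. We keep only the configuration $\eta$ in which
all these arrows are $0$ and all these spins are $2$. By \eqref{eq:certify}, the
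partial inner product of $|a\rangle\otimes\psi_a$ with $\eta$ equals
$\psi_a(\two)\,|a,\two\rangle$. Thus \eqref{eq:lower} follows from
\eqref{eq:omegaB}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:counter}]
Add $\varepsilon>0$ to both sides of \eqref{eq:lower}, take logarithms, and let
$\varepsilon\to0$. By operator monotonicity,
\[
   \langle a,\two|\log\omega_\Lambda|a,\two\rangle
   \,\ge\,\log\bigl(\gamma_\Lambda\,\psi_a(\two)^2\bigr)\,.
\]
We average over $a$ and use \eqref{eq:nu} and \eqref{eq:amplitude}. This gives
\[
   S(\nu_\Lambda|\omega_\Lambda)\,\le\,-|\Lambda|\log2-\log\gamma_\Lambda
   +n\bigl(\log3+4\log(4e)\bigr)+4\sum_{x\in V}\E\log h_a(x)\,.
\]
If the arrows in $\Lambda$ are extended to independent uniform arrows in
$\{e_1,e_2\}$ on all of $\Z^d$, then the number of descendants of a site can only
increase. Hence $\E\log h_a(x)\le8/\sqrt\pi$ by Lemma~\ref{Lem:river}. For fixed
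$\beta$ we have $-\log\gamma_\Lambda=|\Lambda|\log9+o(|\Lambda|)$, and
$n/|\Lambda|\to1$. Altogether,
\[
   \Sup(\nu|\omega)\,\le\,\log\frac{27}2+4\log(4e)+\frac{32}{\sqrt\pi}\,<\,31\,.
\]
The last assertion of the theorem follows from \eqref{eq:Flarge}.
\end{proof}

\begin{remark}
By Theorem~\ref{Thm:counter} and \eqref{eq:Flarge}, the factor
$\beta_0/\beta$ in \eqref{eq:twosided} cannot be replaced by anything larger
than $31/\beta$, even for the single interaction \eqref{eq:model}. In one
dimension the construction breaks down, in accordance with the known results.
The trees are then paths, and the product of the numbers $h_a(x)$ grows like a
factorial.
\fin
\end{remark}

\section{Weak Gibbs states, convexity, and energy fluctuations}
\label{Sec:consequences}
We conclude with three properties of classical Gibbs states which fail for the
model of the previous section.

\begin{corollary}
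\label{Cor:consequences}
Let $d\ge2$, let $\Phi$ and $\nu$ be as in Theorem~\ref{Thm:counter}, and for
every $\beta>0$ let $\omega^\beta$ be any $(\beta,\Phi)$-KMS state.
\begin{itemize}
\item[\rm(a)] If $\beta>31$, then $\omega^\beta$ is not a weak Gibbs state. More
precisely, for large $\ell$ the matrix
$\log\omega^\beta_\Lambda-\log\rho_\Lambda$ has an eigenvalue larger than
$(\beta-31)|\Lambda|$. Hence $\omega^\beta_\Lambda\le C\rho_\Lambda$ requires
$\log C\ge(\beta-31)|\Lambda|$.
\item[\rm(b)] The function $\beta\mapsto\Sup(\nu|\omega^\beta)$ is not convex.
\item[\rm(c)] If $33\le t\le\beta$, then
\[
   \liminf\frac{\log\omega^\beta(e^{tH_\Lambda})}{|\Lambda|}
   \;>\;p\bigl((\beta-t)\Phi\bigr)-p(\beta\Phi)
   \;=\;\lim\frac{\log\Tr\rho_\Lambda e^{tH_\Lambda}}{|\Lambda|}\,.
\]
\end{itemize}
\end{corollary}

\begin{proof}
(a) We have
\[
   \Tr\nu_\Lambda\bigl(\log\omega^\beta_\Lambda-\log\rho_\Lambda\bigr)
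   \,=\,S(\nu_\Lambda|\rho_\Lambda)-S(\nu_\Lambda|\omega^\beta_\Lambda)\,.
\]
By \eqref{eq:F}, \eqref{eq:Flarge} and Theorem~\ref{Thm:counter} this exceeds
$(\beta-31)|\Lambda|$ for large $\ell$. The last statement follows from the
operator monotonicity of the logarithm.

(b) For $\beta\le\beta_0$ the function equals $F(\nu,\beta\Phi)$ by
Theorem~\ref{Thm:twosided}, and so it tends to $F(\nu,0)$ as $\beta\to0$. The
tracial state has specific energy $2/3$. Applying Theorem~\ref{Thm:A} to this
state gives $p(\beta\Phi)\ge p(0)-2\beta/3$, that is,
$F(\nu,\beta\Phi)\ge F(\nu,0)+\beta/3$. So the function is not nonincreasing.
But it is bounded by Theorem~\ref{Thm:counter}, and a bounded convex function on
$(0,\infty)$ is nonincreasing.

(c) By \eqref{eq:DV} with $B=tH_\Lambda$ and Theorem~\ref{Thm:counter}, the
left-hand side is at least $t-31\ge2$. By \eqref{eq:pbounds} the right-hand side
is at most $\log3$.
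\end{proof}

\begin{remark}
Part (a) shows that at low temperature the effective Hamiltonian
$-\beta^{-1}\log\omega_\Lambda$ of a subsystem need not equal $H_\Lambda$ plus a
constant plus a term whose norm is $o(|\Lambda|)$. Part (c) shows that the
generating function of the energy of a subsystem need not be given by the
pressure. By part (b), the convex functional to be used for the quantum inverse
problem is the excess free energy, and not the relative entropy of the
restricted states. Theorem~\ref{Thm:twosided} guarantees that both have the same
zeros.

We do not know whether $\Slow$ and $\Sup$ always coincide, nor whether
Theorem~\ref{Thm:concentration} can be upgraded to a full large deviation
principle.
\fin
\end{remark}

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{theorem}{0}
\section*{Appendix}
Here we collect the two facts about forests which are needed in
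Section~\ref{Sec:model}. The first one is a form of the hook length formula.

\begin{lemma}
\label{Lem:hook}
Let $V$ be a finite rooted forest, and let $h(x)$ be the number of descendants
of $x$, including $x$. Every set $U\subset V$ with $k$ elements has at least
$k!/\prod_{x\in V}h(x)$ orderings in which each vertex precedes its children in
$U$. The same holds with ``follows'' in place of ``precedes''.
\end{lemma}

\begin{proof}
The set $U$ is itself a rooted forest, with the edges of $V$ that join two of its
elements. Its subtree sizes satisfy $h_U(x)\le h(x)$. By the hook length formula
for forests \cite[Section~5.1.4, Exercise~20]{Knut98} the number of orderings is
$k!/\prod_{x\in U}h_U(x)$. Reversing the orderings gives the second statement.
\end{proof}

The second fact is a standard property of Scheidegger's network.

\begin{lemma}
\label{Lem:river}
Let the arrows $a_x$, $x\in\Z^d$, be independent and uniform on $\{e_1,e_2\}$,
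and let $h$ be the number of descendants of the origin, including the origin.
Then $\E\log h\le8/\sqrt\pi$.
\end{lemma}

\begin{proof}
The descendants of generation $k$ are among the points $-ie_1-(k-i)e_2$ with
$0\le i\le k$. Let $D_k\le k+1$ be their number, and assume that their indices
form a nonempty interval $[i_0,i_1]$. The point with index $i$ of the next
generation has the parent with index $i-1$ or $i$, with equal probability. Hence
the indices $i_0+1,\dots,i_1$ belong to descendants, and each of $i_0$ and
$i_1+1$ does so independently with probability $1/2$. The new indices again form
an interval.

Thus $D_k$ is a random walk which starts at $1$, makes steps $-1,0,1$ with
probabilities $\frac14,\frac12,\frac14$, and is absorbed at $0$. Let $T$ be the
time of absorption. By the reflection principle,
\[
   \P(T>k)\,=\,4^{-k}\binom{2k+1}{k}\,=\,2\cdot4^{-(k+1)}\binom{2k+2}{k+1}
   \,\le\,\frac{2}{\sqrt{\pi(k+1)}}\,.
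\]
Consequently,
\[
   \E\log T\,=\,\sum_{k\ge1}\P(T>k)\log\frac{k+1}{k}
   \,\le\,\frac2{\sqrt\pi}\int_1^\infty t^{-3/2}\,\mathrm dt\,=\,\frac4{\sqrt\pi}\,.
\]
The assertion follows because $h=\sum_{k<T}D_k\le T^2$.
\end{proof}

\end{document}
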